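\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{clm}[theorem]{Claim}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\del}{\partial}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\title[One stabilization suffices in high genus]{One stabilization suffices for\\ Heegaard splittings of high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Stabilization Conjecture asserted that two Heegaard splittings of the same genus of a 3-manifold become isotopic once each is stabilized a single time. It is known to be false. We show that in any given closed orientable 3-manifold it fails in at most finitely many genera: if the manifold has a triangulation with $t$ tetrahedra, then the conjecture holds in every genus $g\geq 72t$. In particular, the number of stabilizations that the Reidemeister--Singer theorem requires for splittings of equal genus is bounded in terms of the manifold alone. In a closed hyperbolic 3-manifold, all but finitely many Heegaard splittings become standard after one stabilization.
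\end{abstract}

\maketitle

Throughout, $M$ is a compact, connected, orientable 3-manifold. A {\it Heegaard splitting} of $M$ is a decomposition $M=V\cup_\Sigma W$ in which $W$ is a handlebody and $V$ is a compression body with $\del_-V=\del M$. Putting all of $\del M$ on one side is no restriction when $\del M$ is empty or connected. We refer to the splitting by its surface $\Sigma$, and we require isotopies to respect the order of the two sides. The genus of $\Sigma$ is $g(\Sigma)$, and for $n\geq g(\Sigma)$ we write $\Sigma^{(n)}$ for the stabilization of $\Sigma$ that has genus $n$. A {\it triangulation} $\T$ of $M$ consists of tetrahedra with all their faces identified in pairs, where some vertices may be truncated to produce $\del M$. The least possible number of tetrahedra is $t(M)$. If $\T$ has $t$ tetrahedra, then the frontier of a regular neighborhood of $\del M\cup\T^{(1)}$ is a Heegaard splitting $\Sigma_\T$ of genus $t+1$.

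By the theorem of Reidemeister and Singer, any two Heegaard splittings of $M$ have a common stabilization. The {\it Stabilization Conjecture} (see \cite[Problem~3.89]{Kirby}) predicted that for splittings of equal genus one stabilization is always enough. It was disproved by Hass, Thompson and Thurston~\cite{HTT}, Bachman~\cite{Bachman}, and Johnson~\cite{JohnsonLower}. We prove that it becomes true as soon as the genus is large compared with the number of tetrahedra:

\begin{theorem}
\label{thm:main}
Let $\T$ be a triangulation of $M$ with $t$ tetrahedra and let $\Sigma$ be any Heegaard splitting of $M$. If $n>g(\Sigma)$ and $n\geq 72t$, then $\Sigma^{(n)}$ is isotopic to $\Sigma_\T^{(n)}$.
\end{theorem}

Neither $M$ nor $\Sigma$ is assumed to be irreducible. Applying the theorem to two splittings gives:

\begin{cor}
\label{cor:stab}
Two Heegaard splittings of $M$ of the same genus $g$ are isotopic after at most $72t(M)$ stabilizations. If $g\geq 72t(M)$, they are isotopic after one.
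\end{cor}

The number one cannot be lowered, since Casson and Gordon found manifolds with irreducible splittings of arbitrarily high genus (see \cite{Sedgwick,MSS}). The threshold has to depend on $M$, since for every $g\geq2$ there is a manifold with two splittings of genus $g$ that require $g$ stabilizations~\cite{HTT}.

Li~\cite{Li} proved that a closed orientable irreducible atoroidal 3-manifold has only finitely many Heegaard splittings of each genus, up to isotopy. Combining this with Theorem~\ref{thm:main} we obtain:

\begin{cor}
\label{cor:hyp}
Let $M$ be closed and hyperbolic. With finitely many exceptions up to isotopy, a Heegaard splitting $\Sigma$ of $M$ becomes, after one stabilization, a stabilization of every splitting of genus at most $g(\Sigma)$.
\end{cor}

For example, a fibration of a closed manifold $M$ over $S^1$ with fiber of genus $h$ determines a splitting of genus $2h+1$, made of two fibers and two tubes. If $h\geq 36t(M)$, then after one stabilization this splitting depends only on $h$, and not on the monodromy.

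The proof puts the edges of $\T$ in bridge position with respect to $\Sigma$. Tubing along a bridge removes that bridge at the cost of one stabilization. We show that in high genus the cost can be recovered at once, because the parallel families of a normal surface contain an annulus or M\"obius band that destabilizes the tubed surface. A single spare handle therefore serves to remove the bridges one after another.

\begin{remark}
We place the theorem among earlier results, and name the sources of the ideas that we use.
\begin{enumerate}
\item Our starting point is the theorem of Ichihara, Kobayashi and Rieck~\cite{IKR} that a two sided closed essential surface of genus at least $38t(M)$ is strongly cylindrical. We take from it the idea of finding an annulus by counting parallel families. The earlier theorems of this type for Heegaard splittings bound the Hempel distance by two. They are due to Schleimer~\cite{Schleimer} and, with a linear threshold, to Kobayashi and Rieck~\cite{KR}.
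\item Rubinstein and Scharlemann~\cite{RS} showed that splittings of genera $p\leq q$ of a closed irreducible non-Haken manifold have a common stabilization of genus $5p+8q-9$. A preprint of Johnson~\cite{JohnsonUpper} gives a better linear bound, valid for all closed manifolds. In these bounds the number of stabilizations grows with the genus. We know of no earlier general bound that is independent of the genus, and we use neither result.
\item One stabilization was known to suffice in special cases. See Schultens~\cite{Schultens} for Seifert fibered spaces and Sedgwick~\cite{Sedgwick} for the examples of Casson and Gordon. The latter is the closest precedent for Theorem~\ref{thm:main}.
\item Lemma~\ref{lem:thin} is a form of the thin position of Scharlemann and Thompson~\cite{STthin}, which Hayashi and Shimokawa~\cite{HS} extended to bridge surfaces. Lemma~\ref{lem:normal} is a crude version of the almost normal position of Rubinstein and Stocking~\cite{Stocking}, and Lemma~\ref{lem:pieces} adapts Scharlemann's local detection~\cite{Local}. We give proofs because we must keep track of the number of bridges. Lemma~\ref{lem:Lambda} is in the spirit of Gaboriau's independent generators for systems of isometries~\cite{Gaboriau}.
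\item We have not optimized the constant $72$. We do not know whether, for hyperbolic $M$, one may replace $t(M)$ by a multiple of the volume.
\end{enumerate}
\end{remark}

\section{Setting up the proof of Theorem~\ref{thm:main}}
\label{sec:setup}

Isotope $\Sigma$ so that the untruncated vertices of $\T$ lie in $V$, and truncate them as well. An isotopy of the smaller manifold extends over the deleted balls. So we may assume that all vertices are truncated, allowing spheres in $\del M$. The edges of $\T$ now form a collection $\Gamma$ of at most $6t$ properly embedded arcs. The exterior of $\Gamma$ is the handlebody bounded by $\Sigma_\T$, so $M\setminus\Gamma$ is irreducible.

Unless we say ``in $M$'', isotopies preserve $\Gamma$. Compressing disks and boundary compressing disks are disjoint from $\Gamma$. A simple closed curve on a surface $S$ is {\it essential} if it bounds no disk in $S\setminus\Gamma$.

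A {\it body} is a connected submanifold $C$ of the following form. Take a product $\del_-C\times I$ over a closed, possibly empty surface, meeting $\Gamma$ in {\it vertical} arcs. Take also some balls, each disjoint from $\Gamma$ or meeting it in one unknotted arc, called a {\it bridge}. Then attach 1-handles away from $\Gamma$ and from $\del_-C=\del_-C\times\{0\}$. We require every sphere in $\del_-C$ to meet $\Gamma$, and we put $\del_+C=\del C\setminus\del_-C$.

A {\it meridian} of $C$ is an essential curve on $\del_+C$ that bounds a disk in $C\setminus\Gamma$. A {\it trace} is an arc on $\del_+C$ that, together with a bridge, bounds a disk in $C$ otherwise disjoint from $\Gamma$. A {\it spanning rectangle} is a rectangle in $C$ with two opposite sides on $\del_+C$ and $\del_-C$, whose other two sides are vertical arcs (possibly the same one), and which is otherwise embedded and disjoint from $\Gamma$.

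The exterior of $\Gamma$ in a body is a compression body relative to the boundary, in the sense of Casson and Gordon~\cite{CG}. The usual outermost arc arguments, applied to the cocores of the 1-handles, give the following standard facts.
\begin{enumerate}
\item[(B1)] $C\setminus\Gamma$ is irreducible. Cutting $C$ along a disk in $C\setminus\Gamma$ with boundary in $\del_+C$ yields bodies. If $C$ has no meridian, then it is a product with vertical arcs or a ball with at most one bridge.
\item[(B2)] Given spanning rectangles that are disjoint away from $\Gamma$, the product and the handles can be chosen so that the rectangles are vertical and miss the handles.
\item[(B3)] A nonempty incompressible union of annuli in $C\setminus\Gamma$ with boundary in $\del_+C$ is boundary compressible to $\del_+C$. If the annuli miss a collection of rectangles as in (B2), the boundary compressing disk can be chosen to miss it too.
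\end{enumerate}

A {\it bridge surface} is a Heegaard splitting whose two sides are bodies. Every splitting is isotopic in $M$ to a bridge surface: move $\Gamma$ off the spines, then push its maxima up and its minima down. Let $b(\Sigma)$ be the number of bridges in $W$. A bridge is {\it solitary} if it is the only bridge on its edge. Since $\del\Gamma\subset V$, solitary bridges lie in $W$.

To {\it tube} $\Sigma$ along a bridge $\alpha$ is to transfer a neighborhood of $\alpha$ to the other side. In $M$ this is a stabilization. Suppose that $\alpha$ is not solitary. Then it lies between a bridge $\beta$ and another arc $\beta'$. The new arc $\beta\cup\alpha\cup\beta'$ can be shortened to $\beta'$ by sliding its end along a trace of $\beta$ and over the tube. So the tubed surface is a bridge surface, and $b$ has dropped by one.

We say that a bridge surface $\Sigma$ of genus $g$ {\it simplifies} if there is a bridge surface $\Sigma'$ of genus at most $g$ such that $(b(\Sigma'),g(\Sigma'))<(b(\Sigma),g)$ lexicographically and $\Sigma^{(g+1)}$ is isotopic to $(\Sigma')^{(g+1)}$ in $M$. The main step of the proof is to show that every bridge surface of genus at least $66t$ simplifies.

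\begin{lemma}
\label{lem:simplify}
A bridge surface $\Sigma$ simplifies in each of the following cases.
\begin{enumerate}
\item Some curve is a meridian of both sides.
\item Two traces from opposite sides meet exactly in one common endpoint.
\item After tubing along a non-solitary bridge, there are meridians of the two sides that cross exactly once. This holds, in particular, if a trace of a non-solitary bridge crosses a meridian of the other side exactly once.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1) the two disks form a sphere, which bounds a ball in $M\setminus\Gamma$. The part of $\Sigma$ in this ball has positive genus, so $\Sigma$ destabilizes there by Waldhausen's theorem~\cite{Waldhausen}. In case (2), pushing one bridge across its disk cancels the two bridges. In case (3), tubing and then destabilizing away from $\Gamma$ preserves the genus and lowers $b$.
\end{proof}

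A {\it decomposition} is a pair $(H,F)$ of disjoint closed surfaces that cut $M$ into bodies, each labeled {\it upper} or {\it lower}, as follows. Each component of $H$ is the positive boundary of one lower and one upper body. Each component of $F$ lies in the negative boundary of one upper and one lower body. The surface $\del M$ lies in lower bodies. We coorient $H$ from lower to upper and $F$ from upper to lower, and we require that no loop meeting $H\cup F$ cross it only positively. Along an edge of $\T$ the bridges are then alternately upper and lower.

A {\it flow} for $(H,F)$ is a gradient-like vector field for a Morse function, with the following properties. It is tangent to $\Gamma$, enters $M$ along $\del M$, and crosses $H\cup F$ positively. Its zeros have index $0$ or $1$ in lower bodies and index $2$ or $3$ in upper bodies. Each bridge contains exactly one zero, of index $0$ or $3$, and vertical arcs contain none.

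Let $\Theta_-$ be the graph formed by the descending manifolds of the zeros of index at most $1$. Let $\Theta_+$ be the graph formed by the ascending manifolds of the other zeros. After a small perturbation these graphs are disjoint, so the Morse function can be rearranged by index. Its middle level is a bridge surface $\Sigma$, called the {\it amalgamation} of $(H,F)$. It bounds a regular neighborhood of $\del M\cup\Theta_-$ and meets each trajectory outside $\Theta_\pm$ exactly once. Counting zeros gives
\begin{equation}
\label{eq:chi}
\chi(\Sigma)=\chi(H)-\chi(F).
\end{equation}

Up to isotopy, the amalgamation does not depend on the flow. This is the usual uniqueness of amalgamation (see \cite[Section~3]{Lackenby}), carried out in the exterior of $\Gamma$. Any two handle structures on a lower body are related by isotopies, handle slides, and cancelling pairs of $0$- and $1$-handles. These moves do not change the regular neighborhood of $\del M\cup\Theta_-$. The same holds for an upper body and $\Theta_+$.

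For the rest of this section we fix a bridge surface $\Sigma$ of genus $g$ that {\it does not simplify}.

\begin{lemma}
\label{lem:transfer}
Let $(H,F)$ be a decomposition with amalgamation $\Sigma$ and let $H_0$ be a component of $H$. Then no curve on $H_0$ is a meridian of both sides, no two traces from opposite sides meet exactly in one common endpoint, and no trace of a non-solitary bridge crosses a meridian of the other side exactly once.
\end{lemma}

\begin{proof}
Each configuration involves one disk on each side of $H_0$. Choose a flow for which both disks are unions of trajectories: a meridian disk is the ascending or descending disk of a saddle, and a bridge disk is a cone on the zero in its bridge. Perturb the flow so that the finite set $H_0\cap\Theta_\pm$ misses the two disks. Following trajectories embeds the complement of this set in $\Sigma$. The embedding takes our configuration to one of the same kind on $\Sigma$. An essential curve stays essential, because it is nonseparating or has genus or a point of $\Gamma$ on each side. This contradicts Lemma~\ref{lem:simplify}.
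\end{proof}

The common positive boundary of two bodies $C,C'$ is {\it strongly irreducible} if every meridian of $C$ meets every meridian of $C'$. We need the following consequence of the version of Haken's lemma in \cite[Lemma~1.1]{CG}, applied to the exterior of $\Gamma$ (see also~\cite{HS}).
\begin{enumerate}
\item[(CG)] If $N$ is the union of two bodies $C,C'$ along a strongly irreducible surface, then $N\setminus\Gamma$ is irreducible. If, moreover, $C$ has a meridian, then $\del_-C\setminus\Gamma$ is incompressible in $N\setminus\Gamma$.
\end{enumerate}

\begin{lemma}
\label{lem:thin}
$\Sigma$ is the amalgamation of a decomposition $(H,F)$ in which every component of $H$ is strongly irreducible, no body meeting $F$ is a product with vertical arcs, and $F\setminus\Gamma$ is incompressible in $M\setminus\Gamma$.
\end{lemma}

\begin{proof}
Start with $(\Sigma,\emptyset)$ and apply the following two moves for as long as possible.

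Suppose that a component $H_0$ of $H$ has disjoint meridians on its two sides, bounding disks $D_-$ and $D_+$. In $H$, replace $H_0$ by the two surfaces obtained by compressing it along $D_-$ and along $D_+$. Between them, add to $F$ the surface obtained by compressing along both. This last surface contains no sphere disjoint from $\Gamma$. Indeed, such a sphere would contain copies of both disks. A curve separating the copies of $D_-$ from those of $D_+$ would then be a meridian of both sides of $H_0$, contrary to Lemma~\ref{lem:transfer}.

Suppose that a body meeting $F$ is a product with vertical arcs. Delete its two boundary components, merging it and its two neighbors into one body.

Each move yields a decomposition that shares a flow with the old one, and so has the same amalgamation. Each move replaces a component of $H$ by finitely many (possibly no) components on which the genus plus the number of points of $\Gamma$ is smaller. So the process stops, and the first two conclusions hold. If $F$ were compressible, an innermost disk argument would give a compressing disk with interior disjoint from $F$. This contradicts (B1) and (CG).
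\end{proof}

Fix such a decomposition and put $Q=H\cup F$. An arc in a face of $\T$ is {\it normal} if it joins two different sides of the face that lie in $\Gamma$. It is {\it returning} if both of its ends are on the same such side.

\begin{lemma}
\label{lem:normal}
After an isotopy, $Q$ meets the faces of $\T$ only in normal arcs, every component of $Q$ meets $\Gamma$, and $F$ meets the tetrahedra only in disks.
\end{lemma}

\begin{proof}
As $F\setminus\Gamma$ is incompressible and $M\setminus\Gamma$ is irreducible, we can remove all circles in which $F$ meets the faces. A curve of $F$ running just inside the boundary of a tetrahedron is null-homotopic in $M\setminus\Gamma$, and so bounds a disk in $F\setminus\Gamma$. This disk meets no face, because arcs in faces end on $\Gamma$. No component of $F$ lies inside a tetrahedron, again by incompressibility. Thus $F$ meets the tetrahedra in disks, and every component of $F\cup\del M$ meets $\Gamma$. Following vertical arcs, we see that every component of $H$ does too.

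Let $N$ be a component of $M$ cut along $F$. It is the union of a lower body $C_-$ and an upper body $C_+$ along a component $H_0$ of $H$. The faces of $\T$ meet $N$ in a collection $\mathcal P$ of polygons. We claim that $H_0$ can be isotoped in $N$ so that $H_0\cap\mathcal P$ contains no circle and no arc with both ends on one side of a polygon. If $C_-$ is a collar of a component of $\del M$ with vertical arcs, we simply place $H_0$ close to that component. Otherwise, by (B1) and Lemma~\ref{lem:thin}, each of $C_\pm$ has a meridian or a bridge.

In that case sweep out $N$ by surfaces $H_s$, $0<s<1$, isotopic to $H_0$ and running from a spine of $C_-$ to a spine of $C_+$. Put the sweepout in general position with respect to $\mathcal P$. Call a regular value $s$ {\it low} if $H_s\cap\mathcal P$ contains a meridian or a trace of the lower side, and {\it high} if it contains one of the upper side. If $C_-$ has a bridge, then small values of $s$ are low. If it has a meridian, we arrange the same by pushing the dual edge of the spine through $\mathcal P$. Likewise, values near $1$ are high.

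A low curve and a high curve cannot be disjoint away from $\Gamma$. If they were disjoint altogether, replacing each trace by the boundary of its neighborhood would contradict strong irreducibility. Traces sharing just one endpoint are excluded by Lemma~\ref{lem:transfer}. Traces sharing both endpoints would give a closed component of $\Gamma$. So no value is both low and high. The curves of intersection just before and just after a critical value can be made disjoint away from $\Gamma$ on the critical level, since $\mathcal P$ is two sided. So a low interval is never adjacent to a high one. Hence some regular value $s$ is neither low nor high.

Using the irreducibility in (CG), remove the circles of $H_s\cap\mathcal P$ that are inessential on $H_s$. This creates no new curves of intersection. A remaining circle that is innermost in $\mathcal P$ would be a meridian, so there is none. An outermost arc with both ends on one side of a polygon would then be a trace, so there is none of those either. This proves the claim.

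Do this in every $N$. An outermost returning arc of $Q$ would cut off a subarc of $\Gamma$ with both ends on the same component of $Q$. That subarc is a bridge, so the returning arc lies in $H$, which the claim excludes.
\end{proof}

The normal arcs cut each of the $2t$ faces into a {\it central hexagon} and three stacks of rectangles. Call a rectangle {\it thick} if its two sides in $\Gamma$ are bridges. Every other rectangle is a spanning rectangle of its body.

The four faces of a tetrahedron, taken before identifications, form a four-holed sphere. The normal arcs join up on it to form {\it normal curves}. These cut it into regions, and a region containing $k$ central hexagons has Euler characteristic $-k/2$. So there are at most five stacks of annuli made of rectangles, and one or two {\it central regions}, which have at most six boundary curves in total. An annulus is {\it thick} if its rectangles are.

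For a union $S$ of components of $Q$, let $x(S)$ be the number of points of $S\cap\Gamma$, minus the number of normal arcs of $S$, plus the number of normal curves of $S$. By Lemma~\ref{lem:normal}, $x(F)=\chi(F)$.

\begin{lemma}
\label{lem:pieces}
$x(H)\leq\chi(H)+18t$.
\end{lemma}

\begin{proof}
Let $H_0$ be a component of $H$, and let $\Delta$ be one of the balls into which $F$ cuts a tetrahedron. Let $S$ be $\del\Delta$ pushed slightly inwards, and identify the normal curves of $H_0$ on $\del\Delta$ with the curves of $H_0\cap S$. Each of them is adjacent to points of $\Gamma$ on the outside of $S$. So it is inessential exactly when it bounds a disk component of $H_0\cap\Delta$.

Suppose that some of these curves are essential. One that is innermost on $S$ among them is a meridian of a body $C$ adjacent to $H_0$. Let $C'$ be the other adjacent body. Take disjoint disks in $C\setminus\Gamma$ bounded by all those curves of $H_0\cap S$ that are meridians of $C$. Let $C_0\subset C$ be a neighborhood of $H_0$ and these disks, with every boundary sphere disjoint from $\Gamma$ filled in by a ball. By (CG), the manifold $N_0=(C_0\cup C')\setminus\Gamma$ is irreducible, and $\del_-C_0\setminus\Gamma$ is incompressible in it. We make three observations.

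First, {\it every essential curve of $H_0\cap S$ is a meridian of $C$.} Otherwise, let $\gamma$ be innermost on $S$ among the curves that bound no disk in $C\setminus\Gamma$. If the region of $S$ just inside $\gamma$ lies in $C$, then $\gamma$ is null-homotopic in $C\setminus\Gamma$. If that region lies in $C'$, then $\gamma$ is null-homotopic in $N_0$. Now $\gamma$ is parallel in $C_0$ to a curve on $\del_-C_0$ or on one of the filled spheres, so again $\gamma$ is null-homotopic in $C\setminus\Gamma$. In both cases Dehn's lemma gives a contradiction.

Second, {\it every component $X$ of $H_0\cap\Delta$ is planar.} Take a component of $S\cap C'$ adjacent to $X$ and cap it off by disks in $C_0$. The result is a sphere in $N_0$ that has $X$ on one side and points of $\Gamma$ on the other. If $X$ had positive genus, its side would contain a component of $\del_-C_0$. Then neither side would be a ball in $N_0$.

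Third, let $\gamma$ be an essential normal curve, and suppose that the region adjacent to it in $C'$ is one of the annuli in a stack. We claim that {\it this annulus is thick and all its bridges are solitary.} By Lemma~\ref{lem:transfer}, $\gamma$ bounds no disk in $C'\setminus\Gamma$. So the other boundary curve $\gamma'$ also lies in $H_0$, and the corresponding annulus $A\subset S$ is incompressible in $C'\setminus\Gamma$. By (B3), $A$ has a boundary compressing disk $E$. Boundary compressing $A$ gives a disk whose boundary misses the meridian $\gamma$, and is therefore inessential. It follows that $\gamma\cup\gamma'$ bounds an annulus in $H_0\setminus\Gamma$ containing the arc $E\cap H_0$. This annulus lies inside $S$, and hence so does $E$. Given any bridge of our thick annulus, slide $E$ around $A$ and extend it across $S$ to that bridge. We get a trace crossing $\gamma$ exactly once. By Lemma~\ref{lem:transfer} the bridge is solitary.

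Each of the six edges of a tetrahedron contains at most one solitary bridge, and a thick annulus contains at least three bridges of the tetrahedron. So a tetrahedron has at most two annuli as in the third observation. Every other essential normal curve bounds a central region. Hence a tetrahedron has at most $4+6=10$ essential normal curves. A planar component with $k$ boundary curves contributes $2k-2$ to $x(H)-\chi(H)$, so each tetrahedron contributes at most $18$.
\end{proof}

Let $K\subset M$ be the graph with a vertex at the midpoint of each bridge and an edge along the midline of each thick rectangle. Vertices, edges and thick annuli are upper or lower according to the body that contains them. Let $v$, $e$ and $f$ be the numbers of upper vertices, upper edges and upper thick annuli.

\begin{lemma}
\label{lem:count}
$v-e+f\leq 1-g+15t$.
\end{lemma}

\begin{proof}
Give the points on $\Gamma$, the normal arcs and the normal curves of $H$ weight $1$, and give those of $F$ weight $-1$. Each of these objects bounds exactly one upper region of an edge, a face or a four-holed sphere, respectively. We sum the weights region by region. Bridges, thick rectangles and thick annuli receive $2$. The other arcs, rectangles and annuli receive $0$. A central hexagon receives at most $3$, and the central regions of one tetrahedron together receive at least $-6$. Thus
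$$x(H)-x(F)\geq 2v-(2e+6t)+(2f-6t).$$
By Lemma~\ref{lem:pieces} and~(\ref{eq:chi}), the left hand side is at most $2-2g+18t$.
\end{proof}

The edges of $K$ in one stack of rectangles form a linearly ordered {\it parallel family}, and so do the thick annuli in one stack of annuli. There are at most $6t$ families of edges and at most $5t$ families of annuli. Consecutive members of a family are {\it neighbors}. Since bridges alternate along $\Gamma$, one of any two neighbors is upper and the other is lower. A {\it run} of a set of edges is a maximal string of consecutive edges of one family that belong to the set.

For a subgraph $\Lambda\subset K$, let $\widehat\Lambda$ be its thickening transverse to the bridges and the rectangles. This is a possibly non-orientable surface, with a disk for each vertex and a band for each edge. The next lemma makes the boundary of each component connected while breaking the parallel families in only a few places.

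\begin{lemma}
\label{lem:Lambda}
There is a subgraph $\Lambda\subset K$ containing all the vertices such that:
\begin{enumerate}
\item every component of $\widehat\Lambda$ has connected boundary;
\item $\Lambda$ omits at most $f+6t$ upper edges;
\item the edges of $\Lambda$ form at most $22t$ runs.
\end{enumerate}
\end{lemma}

\begin{proof}
We use coefficients in $\mathbb Z/2$. Each boundary circle of $\widehat K$ determines a 1-chain in $K$. Let $B$ be the span of these chains. A boundary circle either follows a thick annulus or crosses a central hexagon next to one of its three sides in $\Gamma$. There are at most $6t$ circles of the second kind. Let $B'\subset B$ be the span of the thick annuli that have two neighbors. At most $10t$ thick annuli do not, so
$$\dim B-\dim B'\leq 16t.$$

Order all the edges of $K$ so that each family is an interval carrying its own linear order. The {\it leading edge} of a nonzero chain is the largest edge in it. Let $J$ and $J'\subset J$ be the sets of leading edges of the nonzero elements of $B$ and $B'$. By Gaussian elimination, $|J|=\dim B$ and $|J'|=\dim B'$. Let $\Lambda$ be $K$ with the edges of $J$ deleted.

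Consider the dual graph of $\widehat K$, which has a vertex for each boundary circle and an edge for each band. Its components correspond to those of $\widehat K$, and $B$ is its cut space. Every nonempty cut meets $J$, and $|J|=\dim B$. So $J$ is a maximal forest of the dual graph. As we cut the bands of $J$ one at a time, each cut merges two different boundary circles, until one circle is left in each component. This proves~(1).

The space $B$ is the direct sum of its upper and lower parts. So the number of upper edges in $J$ is the dimension of the upper part, which is at most $f+6t$. This proves~(2).

Let $\sigma$ be the linear map that sends each edge having two neighbors to the sum of those neighbors. If a thick annulus has two neighbors, then so does each of its edges, and $\sigma$ sends its chain to the sum of the chains of the two neighboring annuli. Hence $\sigma(B')\subset B$. If $z\in B'$ has leading edge $\epsilon$, then the leading edge of $\sigma(z)$ is the successor of $\epsilon$ in its family. So every edge of $J'$ is followed in its family by an edge of $J$. A run of $\Lambda$ therefore starts either at the beginning of a family or just after an edge of $J\setminus J'$. There are at most $6t+16t$ such places, which proves~(3).
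\end{proof}

Call an edge of $\Lambda$ {\it inner} if it has two neighbors and both lie in $\Lambda$. At most $44t$ edges of $\Lambda$ are not inner. By Lemmas~\ref{lem:count} and~\ref{lem:Lambda}, the number of upper inner edges is at least
$$e-f-50t\ \geq\ v+g-1-65t.$$
A nonempty graph with at least as many edges as vertices contains a cycle. We have established:

\begin{pro}
\label{pro:cycle}
If $g\geq 66t$, then $\Lambda$ contains an embedded cycle made of upper inner edges.
\end{pro}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

We first show that every bridge surface of genus at least $66t$ simplifies. Suppose that $\Sigma$ is a counterexample. Keep the notation of Section~\ref{sec:setup}, and let $a$ be the cycle given by Proposition~\ref{pro:cycle}.

For an edge $\epsilon$ of $a$, let $P_\epsilon$ be the rectangle in a face of $\T$ that lies between the two neighbors of $\epsilon$. It consists of the thick rectangle of $\epsilon$, possibly some spanning rectangles on either side, and half of the thick rectangle of each neighbor.

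\begin{clm}
\label{clm:flow}
There is a flow for $(H,F)$ for which each $P_\epsilon$ is a union of trajectories and meets $\Theta_-$ exactly in the two neighbors of $\epsilon$.
\end{clm}

\begin{proof}
Fix a body $C$. Each component of $\widehat\Lambda$ in $C$ thickens, along the bridges and the thick rectangles, to an $I$-bundle with horizontal boundary in $\del_+C$. Call these bundles {\it blocks}. They are disjoint from each other and from the spanning rectangles in which $C$ meets the faces. By Lemma~\ref{lem:Lambda}(1), the frontier of each block is a single annulus.

The union of these annuli is incompressible in $C\setminus\Gamma$. There is no compressing disk inside a block, because the base of the block meets $\Gamma$. A compressing disk outside the blocks would cap off a base to a closed surface in $C$ that crosses a bridge once. This is impossible, since every closed surface in $C$ is homologous mod $2$ to a union of components of $\del_-C$.

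By (B3), the annuli have a boundary compressing disk $E$ that misses the spanning rectangles. A fiber of an $I$-bundle is not homotopic, relative to its ends, into the horizontal boundary. So $E$ lies outside the blocks. Let $U$ be the union of a neighborhood of $E$ and the block that $E$ meets. Then $U$ is the block with a ball attached along a disk, and the frontier of $U$ in $C$ is a disk. Cut $U$ off and repeat the argument in the remaining body, each time pushing the boundary compressing disk off the earlier cuts. In the end $C$ is a boundary connected sum of pieces $U$, one for each block, and a body that contains the spanning rectangles.

Each piece $U$ is a regular neighborhood of a component of $\Lambda$. If $C$ is lower, give $U$ a field with a source at each vertex and a saddle at the midpoint of each edge, tangent to $\Lambda$, to the bridges, and to the thick rectangles of the edges of $\Lambda$. If $C$ is upper, use the reverse of this field. By (B2), the remaining body carries a field tangent to the spanning rectangles. Join these fields by adding one saddle for each cutting disk.

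Doing this in every body gives a flow that is tangent to each $P_\epsilon$. The neighbors of $\epsilon$ lie in $\Theta_-$, and $\epsilon$ lies in $\Theta_+$. Every other trajectory in $P_\epsilon$ runs from a zero of index at most $1$ to a zero of index at least $2$, so it lies in neither graph. The perturbation that makes $\Theta_-$ and $\Theta_+$ disjoint can therefore be supported away from the rectangles $P_\epsilon$.
\end{proof}

We use this flow to form the amalgamation, which is $\Sigma$. Thus $V$ is a thin neighborhood of $\del M\cup\Theta_-$. Each $P_\epsilon$ meets $W$ in a rectangle, two of whose sides are bridges of $\Sigma$. These bridges correspond to the endpoints of $\epsilon$. The rectangles $P_\epsilon\cap W$ are disjoint away from $\Gamma$, and $a$ is embedded. Hence
$$A=\bigcup_{\epsilon\subset a}(P_\epsilon\cap W)$$
is an annulus or a M\"obius band properly embedded in $W$. It meets $\Gamma$ in one spanning arc for each vertex of $a$. None of these bridges is solitary, as each is adjacent to bridges in $V$.

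Let $\epsilon$ be the largest edge of $a$ in the order used in Lemma~\ref{lem:Lambda}, and let $\epsilon'$ be its successor in its family. Then $\epsilon'$ is a neighbor of $\epsilon$ and of no other edge of $a$. So the disk $D\subset V\setminus\Gamma$ dual to the edge $\epsilon'$ of $\Theta_-$ crosses $\del A$ exactly once.

Choose one bridge $\alpha\subset A$, and push $A$ slightly off the others. Tubing along $\alpha$ cuts $A$ into a disk disjoint from $\Gamma$, and the boundary of this disk crosses $\del D$ exactly once. By Lemma~\ref{lem:simplify}(3), $\Sigma$ simplifies. This contradiction shows that {\it every bridge surface of genus at least $66t$ simplifies.}

\medskip

Now fix $n\geq 72t$. We prove that $\Sigma^{(n)}$ is isotopic to $\Sigma_\T^{(n)}$ in $M$ for every bridge surface $\Sigma$ with $g(\Sigma)<n$. We argue by induction on the pair $(b(\Sigma),g(\Sigma))$, ordered lexicographically.

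If $g(\Sigma)\geq 66t$, then $\Sigma$ simplifies to a bridge surface $\Sigma'$ with $g(\Sigma')\leq g(\Sigma)<n$. Since $n\geq g(\Sigma)+1$, the splittings $\Sigma^{(n)}$ and $(\Sigma')^{(n)}$ are isotopic in $M$, and the inductive hypothesis applies to $\Sigma'$.

If $g(\Sigma)<66t$ and some bridge is not solitary, tube along it. The result is a stabilization of $\Sigma$ that has smaller $b$ and genus at most $66t<n$, so the inductive hypothesis applies again.

Finally, suppose that $g(\Sigma)<66t$ and every bridge is solitary. There are at most $6t$ bridges. Tubing along all of them gives a stabilization $\Sigma'$ of $\Sigma$ of genus less than $72t$. One side of $\Sigma'$ is a neighborhood of $\del M\cup\Gamma$ with 1-handles attached, and the other is a handlebody. So $\Sigma'$ is a Heegaard splitting of the exterior of $\Gamma$, which is the handlebody bounded by $\Sigma_\T$. Every Heegaard splitting of a handlebody is obtained by stabilizing a boundary parallel surface~\cite{STproduct}. Hence $\Sigma^{(n)}=(\Sigma')^{(n)}$ is isotopic to $\Sigma_\T^{(n)}$.

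Since every Heegaard splitting is isotopic in $M$ to a bridge surface, Theorem~\ref{thm:main} follows. \qed

\end{document}
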